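\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\K}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Fp}{\overline{\mathbf F}_p}
\newcommand{\spe}{{\rm sp}\,}
\newcommand{\pH}{{}^{\rm p}{\cal H}}

\begin{document}

\title{On good reduction of \'etale sheaves\\ and heights of singular supports}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the singular support in characteristic $0$ controls the primes at which the six operations on \'etale sheaves fail to commute with reduction. The logarithm of the product of the new bad primes is bounded linearly by the height of the singular support. The proof rests on a criterion for local acyclicity in mixed characteristic that assumes no transversality, no tameness and no normal crossing compactification. For a variety in $\A^n$ defined by a fixed number of equations of degree $d$ and logarithmic height $h$, the bad primes divide an integer $N$ with $\log N=O(d^n(h+\log 2d))$, and the term $d^nh$ is optimal. We obtain a bound of the same size in the generic vanishing theorem of Katz--Laumon for exponential sums.
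\end{abstract}

Over a field, the singular support and the characteristic cycle of a constructible sheaf were constructed by Beilinson \cite{SS} and Saito \cite{CC}. In mixed characteristic, Saito \cite{S} constructed a saturated relative singular support. Ooe and Takeuchi \cite{OT} proved that the absolute one exists and bounded its dimension. This theory gives a condition for local acyclicity over the base, and the condition is preserved by transversal pull-backs \cite[Lemmas 1.6.4, 1.6.5]{S}. Most sheaves, however, are built using pull-backs that are not transversal. The constant sheaf of a singular variety is already an example. Over ${\mathbf C}$ there are estimates for such pull-backs \cite{Gin}, \cite{KS}, but wild ramification makes them false in characteristic $p$. We show that in mixed characteristic the singular support of the generic fiber is enough to control all six operations, outside a set of primes that it determines.

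Let $S$ be a trait of mixed characteristic. We say that a sheaf on $\PP^n_S$ has {\em good reduction} if its restriction to the generic linear subspace of every dimension is locally acyclic. For a perverse sheaf, this means exactly that the characteristic cycle commutes with specialization (Theorem \ref{thmgood}). The main local result is Theorem \ref{thmext}. Suppose that a perverse sheaf on $\A^n_S$ is locally acyclic and that its characteristic cycle commutes with specialization. If the polar degrees of this cycle do not drop modulo $p$, then the extension by zero to $\PP^n_S$ has good reduction. Nothing is assumed about the size of $p$ or the ramification at infinity.

Over $\Z$, we attach two numbers to a sheaf $\F$. The first, $d(\F)$, is the degree of its singular support in characteristic $0$. The second, $h(\F)$, is the height of this singular support plus the sum of $\log p$ over the primes of bad reduction. Theorem \ref{thmsix} states that, for a fixed morphism $f$ and for each of the functors $T=f^*,f^!,f_!,f_*,D$,
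$$d(T\F)\leqq c\cdot d(\F),\qquad h(T\F)\leqq c\cdot h(\F),$$
and that
$$h(\F\otimes\G)\leqq c\cdot\bigl(h(\F)d(\G)+d(\F)h(\G)\bigr).$$
The constants depend neither on the sheaves nor on the coefficient field, and the ranks of the sheaves do not enter. Corollary \ref{corvar} and Theorem \ref{thmexp} give the applications to varieties and to exponential sums.

That there are only finitely many bad primes is Deligne's generic base change theorem \cite{TF}. Hu and Yang \cite{HY} proved the corresponding generic statement for singular supports and characteristic cycles. These results give no bound on the exceptional primes. Applying them to a universal family gives a bound linear in the height of the equations, with an unspecified dependence on their degree. The inequalities above are modeled on those of Sawin, Forey, Fres\'an and Kowalski \cite{QST} for Betti numbers over a field, and are their arithmetic counterpart. In relative dimension $1$, Theorem \ref{thmgood} is essentially the theorem of Deligne and Laumon \cite{Lau}, which we use. The idea that constancy of polar invariants forces topological triviality is due to Teissier \cite{Te} in complex geometry; see also \cite{Ti} and \cite{DP} for affine varieties. Their methods use isotopies and Morse theory.

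We replace isotopies by two opposite inequalities. In characteristic $0$, a certain Euler characteristic equals a polar degree. In characteristic $p$, it is at least the polar degree, because Swan conductors are non-negative. On the other hand, perversity of vanishing cycles shows that it can only drop under specialization. So if the polar degree is preserved, the vanishing cycles are zero.

The results are limited to locating the bad primes. We prove no conductor formula, and we do not describe the wild ramification at those primes.

Section \ref{sgood} defines good reduction, characterizes it by characteristic cycles and relates it to the singular support of \cite{S}. Section \ref{sext} proves the criterion for extension across a hyperplane. Section \ref{sht} combines it with the arithmetic B\'ezout inequality.

\tableofcontents

\bigskip
The letter $\Lambda$ denotes a finite field and $\ell$ its characteristic. A {\em sheaf} on $X$ means an object of $D^b_c(X[1/\ell],\Lambda)$. It is {\em locally constant} if its cohomology sheaves are. All functors are derived.

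\section{Good reduction}\label{sgood}

\subsection{Characteristic cycles over a field}

Let $X$ be smooth of dimension $n$ over an algebraically closed field $k$ of characteristic $\neq\ell$, and let $\F$ be a sheaf on $X$. We use the following facts.

(a) The singular support $SS\F\subset T^*X$ is a closed conical subset of pure dimension $n$, and $SS\F=\bigcup_iSS\,\pH^i\F$. For a proper $f$, we have $SSf_*\F\subset f_\circ SS\F$. If $X=\PP^n$, the universal hyperplane $\PP(T^*\PP^n)\to\PP^{n\vee}$ is universally locally acyclic for the pull-back of $\F$ outside $\PP(SS\F)$ \cite{SS}.

(b) The characteristic cycle $CC\F$ is supported on $SS\F$. At an isolated characteristic point $x$ of a function $t$, it satisfies the Milnor formula $-\dim{\rm tot}\,\phi_x(\F,t)=(CC\F,dt)_x$. If $\F$ is perverse, then $CC\F$ is effective with support $SS\F$. It is compatible with closed immersions, duality and external products \cite[Section 5]{CC}, \cite[Theorem 2.2]{Ext}.

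(c) If $g$ is properly $SS\F$-transversal, then $CCg^*\F=g^!CC\F$. If $X$ is projective, then $\chi(X,\F)=(CC\F,T^*_XX)$ \cite[Theorems 7.6, 7.13]{CC}.

(d) In characteristic $0$, the components of $SS\F$ are conormal varieties. Over ${\mathbf C}$, the cycle $CC\F$ is the usual one, since both satisfy the Milnor formula. In particular it depends only on the Euler characteristics of the stalks \cite[Chapter IX]{KS}.

Suppose that $X$ is a product of projective spaces. The {\em class} of a conical $n$-cycle on $T^*X$ is the class of its closure in the Chow group of the projective completion of $T^*X$. This group is free and independent of $k$.

\begin{lm}\label{lmclass}
{\rm 1.} Fix a Segre--Veronese embedding of $X$. The Euler characteristic of $\F$ on the generic linear section of a given codimension is a linear function of the class of $CC\F$, independent of $k$.

{\rm 2.} If $X=\PP^n$, the Euler characteristics of $\F$ on the generic linear subspaces of dimensions $0,\ldots,n$ determine the class of $CC\F$.
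\end{lm}

\begin{proof}
1. The generic section $Y$ is smooth and properly $SS\F$-transversal, since $\dim SS\F=n$. By (c), we have $\chi(Y,\F)=\pm(CC\F,T^*_YX)$. By transversality, the closures of these cycles do not meet at infinity. Hence this number is the intersection number of their classes.

2. The Chow group has rank $n+1$. The values of the $n+1$ linear functions on the constant sheaves of $\PP^0\subset\cdots\subset\PP^n$ form an invertible triangular matrix.
\end{proof}

Let $n\geqq1$ and let $\PP(V)$ be the space of cubic hypersurfaces in $\PP^n$. For a closed conical subset $C\subset T^*\PP^n$, set
$$E(C)=\{(x,F)\in\PP^n\times\PP(V)\mid F(x)=0,\ dF(x)\in C\},$$
and let $\Delta(C)\subset\PP(V)$ be its image. The set $E(C)$ is the projectivization of the inverse image of $C$ by a surjection of vector bundles onto a twist of $T^*\PP^n$. For a conical $n$-cycle $Z$, flat pull-back and proper push-forward therefore define a cycle $E(Z)$ and a divisor $\Delta(Z)$.

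\begin{lm}\label{lmcubic}
{\rm 1.} Assume $\dim C\leqq n$ and let $(x,\xi)$ be a closed point of $T^*\PP^n$. For a general cubic form $F$ with $F(x)=0$ and $dF(x)=\xi$, there is no $y\neq x$ with $(y,F)\in E(C)$.

{\rm 2.} The map $Z\mapsto\Delta(Z)$ is injective on conical $n$-cycles.
\end{lm}

\begin{proof}
1. These forms constitute an affine space $W$. Cubic forms separate $1$-jets at two distinct points, so $W$ surjects onto the $1$-jets at each $y\neq x$. The pairs $(y,F)$ in question thus form a set of dimension at most $\dim C+\dim W-(n+1)<\dim W$.

2. Let $C\neq C'$ be irreducible of dimension $n$. Apply 1 to $C\cup C'$ and a point of $C$ not in $C'$. We obtain a point of $\Delta(C)$, not in $\Delta(C')$, whose fiber in $E(C)$ is a single point. Hence $\Delta(C)$ and $\Delta(C')$ are distinct prime divisors.
\end{proof}

\subsection{Good reduction and characteristic cycles}

Until the end of Section \ref{sext}, $S$ is the spectrum of an excellent strictly henselian discrete valuation ring of characteristic $(0,p)$, with $p\neq\ell$. Let $\bar s$ and $\bar\eta$ be algebraically closed geometric points over its closed and generic points. We write ${\rm sp}$ for the specialization of cycles from $\bar\eta$ to $\bar s$. It commutes with flat pull-back, proper push-forward and Gysin maps \cite[20.3]{Ful}.

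Let $X$ be of finite type over $S$. We call a sheaf $\F$ on $X$ {\em acyclic} if $X\to S$ is locally acyclic relatively to $\F$, that is, if the complex $\Phi\F$ of vanishing cycles is $0$. This condition is invariant under extension of traits \cite[3.7]{TF}.

We normalize the perverse $t$-structure on $X$ so that restriction to the generic fiber is $t$-exact. By theorems of Gabber, the nearby cycles $\Psi$ and the vanishing cycles $\Phi$ are then $t$-exact \cite[4.5, 4.6]{Ill}. So is $j_!$ for an affine open immersion $j$, by \cite[Expos\'e XV]{ILO} and duality. It follows that the perverse cohomology sheaves of an acyclic sheaf are acyclic. An acyclic sheaf with perverse generic fiber is perverse, and its closed fiber is perverse.

Let $G=GL_{n+1,S}$ and let $T$ be the strict localization of $G$ at the generic point of the closed fiber. It is a trait. For $0\leqq m\leqq n$, the morphism $G\times_S\PP^m_S\to\PP^n_S$, $(g,x)\mapsto gx$, is smooth. For a sheaf $\F$ on $\PP^n_S$, let $\F_m$ be the pull-back of $\F[m-n]$ to $\PP^m_T$. The functor $\F\mapsto\F_m$ is $t$-exact. On each geometric fiber, it is the shifted restriction to the generic linear subspace of dimension $m$. We denote the two Euler characteristics of $\F_m$ by $\chi_m(\F_{\bar\eta})$ and $\chi_m(\F_{\bar s})$.

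\begin{df}\label{dfgood}
We say that a sheaf $\F$ on $\PP^n_S$ has good reduction if $\F_m$ is acyclic over $T$ for every $0\leqq m\leqq n$.
\end{df}

Taking $m=n$, we see that such a sheaf is acyclic. The converse fails. The direct image of $\Lambda$ by the endomorphism $x\mapsto x^p$ of $\PP^1_S$ is acyclic, but its generic ranks on the two fibers are $p$ and $1$. Good reduction is preserved by cones. By $t$-exactness, it is also preserved by perverse cohomology and perverse subquotients.

\begin{lm}\label{lmdrop}
Let $\cP$ be a perverse sheaf on $\PP^n_S$. Assume that $m=0$ or that $\cP_{m-1}$ is acyclic. Then $\chi_m(\cP_{\bar\eta})\geqq\chi_m(\cP_{\bar s})$, and equality holds if and only if $\cP_m$ is acyclic.
\end{lm}

\begin{proof}
The difference is the Euler characteristic of the perverse sheaf $\Phi\cP_m$. So it suffices to show that $\Phi\cP_m$ has finite support. This is clear for $m=0$. For $m\geqq1$, the sheaf $(\cP_m)_{m-1}$ is obtained from $\cP_{m-1}$ by an extension of traits. Replacing $S,\cP$ by $T,\cP_m$, we may assume $m=n$.

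By assumption, $\PP^{n-1}_T\to T$ is locally acyclic for $\cP_{n-1}$. The morphism $T\to S$ is a limit of smooth morphisms and is locally acyclic for $\Lambda$. Hence the composition is locally acyclic for $\cP_{n-1}$ \cite[Corollary 1.2.5.1]{S}. By smooth base change, $\Phi\cP$ vanishes on the image of the closed fiber of $\PP^{n-1}_T$. Thus its support misses the generic hyperplane and is finite.
\end{proof}

\begin{thm}\label{thmgood}
For a perverse sheaf $\cP$ on $\PP^n_S$, the following conditions are equivalent:

{\rm (1)} $\cP$ has good reduction.

{\rm (2)} $\chi_m(\cP_{\bar\eta})=\chi_m(\cP_{\bar s})$ for every $m$.

{\rm (3)} $CC\cP_{\bar s}=\spe CC\cP_{\bar\eta}$.
\end{thm}

\begin{proof}
The equivalence (1)$\Leftrightarrow$(2) follows from Lemma \ref{lmdrop} by induction on $m$. Specialization preserves classes, so Lemma \ref{lmclass}.1 gives (3)$\Rightarrow$(2).

(2)$\Rightarrow$(3): We may assume $n\geqq1$. By Lemma \ref{lmclass}.2, the two characteristic cycles have the same class. The same then holds for $\cP\boxtimes\Lambda[1]$ on $\PP^n\times\PP^1$. By Lemma \ref{lmclass}.1 and (2)$\Rightarrow$(1), the direct images of $\cP$ and of $\cP\boxtimes\Lambda[1]$ by the embeddings defined by $\cO(3)$ and $\cO(3,1)$ have good reduction.

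Let $Y\subset\PP^n\times\PP^1$ be the generic hypersurface of bidegree $(3,1)$. It is defined over a trait $S'$, which we may take complete with algebraically closed residue field. The projection $t\colon Y\to\PP^1_{S'}$ is the generic pencil of cubics, given by a line $L\subset\PP(V)$. Put $\K=t_*(\cP|_Y)$. Since $\cP|_Y$ is acyclic, so is $\K$. Since $\cP$ is acyclic on the generic cubic, $\K$ is locally constant near the generic point of the closed fiber. Hence $\K$ is locally constant outside a divisor $D$ finite and flat over $S'$.

On a geometric fiber, let $a(\K)=\sum_ya_y\cdot[y]$ be the Artin divisor, where $a_y={\rm rank}\,\K-{\rm rank}\,\K_y+{\rm Sw}_y\K$. For a closed point $x$ of the closed fiber, we have
$$a_x(\K_{\bar s})-\sum_{y\mapsto x}a_y(\K_{\bar\eta})=\sum_i(-1)^i\dim\Phi^i_x\K .$$
Indeed, both sides are additive in $\K$. The formula is immediate for sheaves supported on $D$, and it is \cite[Th\'eor\`eme 5.1.1]{Lau} for the extension by zero of a local system on the complement. Since $\K$ is acyclic, we obtain $a(\K_{\bar s})=\spe a(\K_{\bar\eta})$.

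On each geometric fiber, $Y$ meets $E(SS\cP)$ in finitely many points, all outside the base locus, because $L$ is generic. Elsewhere $t$ is locally acyclic by (a). At these points, $(CC\cP,dt)$ is the intersection multiplicity of $E(CC\cP)$ with $Y$. The Milnor formula and the projection formula give
$$a(\K)=-\Delta(CC\cP)|_L .$$
A divisor is determined by its restriction to the generic line, and $\Delta$ commutes with specialization. Hence $\Delta(CC\cP_{\bar s})=\Delta(\spe CC\cP_{\bar\eta})$, and (3) follows from Lemma \ref{lmcubic}.2.
\end{proof}

Let $X$ be a product of projective spaces over $S$. We say that a sheaf $\F$ on $X$ has good reduction if its direct image by a Segre--Veronese embedding does. By Theorem \ref{thmgood}, this means that every $\pH^i\F$ satisfies (3) on $X$. So the choice of embedding does not matter. In this case, $SS\F_{\bar s}$ is the closed fiber of the closure of $SS\F_{\bar\eta}$, by (a) and (b).

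\subsection{Functoriality}

For $a\colon X\to S$, we put $D\F={\cal H}om(\F,a^!\Lambda)$.

\begin{pr}\label{prfun}
{\rm 1.} On products of projective spaces, good reduction is preserved by $D$ and by external products. For an acyclic sheaf, $D$ commutes with restriction to the closed fiber.

{\rm 2.} Let $f\colon X=\PP^a_S\times_S\PP^b_S\to\PP^b_S$ be the projection and let $\F$ have good reduction on $X$. Let $C\subset T^*X/S$ be a closed conical subset containing the singular support of the generic fiber. If both fibers of $f_\circ C$ have dimension at most $b$, then $f_*\F$ has good reduction.
\end{pr}

\begin{proof}
We may assume that the sheaves are perverse.

1. Let $i$ be the immersion of the closed fiber. If $\F$ is acyclic, then $i^!\F=i^*\F(-1)[-2]$ by \cite[Corollary 1.2.6]{S}, and hence $i^*D\F=Di^*\F$. The sheaf $D\F$ is perverse, and it inherits condition (3) by (b). An external product of acyclic perverse sheaves is acyclic by the K\"unneth formula \cite[4.7]{Ill}, and so it is perverse. It also inherits (3) by (b).

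2. Let $L\subset\PP^b_T$ be the generic linear subspace of some dimension. By the assumption on dimensions, $L$ is $f_\circ C$-transversal on both fibers. Hence $g\colon\PP^a\times L\to X$ is $C$-transversal. Since $L$ is generic, $g$ is properly transversal to the singular supports of both fibers of $\F$. A shift of $g^*\F$ is perverse, and it satisfies (3) by (c). Thus $g^*\F$ is acyclic. By proper base change, so is $(f_*\F)|_L$.
\end{proof}

\subsection{The Radon transform and the saturated singular support}

Let $q,q^\vee$ be the projections from the universal hyperplane to $\PP^n_S$ and to its dual. The Radon transform of $\F$ is $q^\vee_*q^*\F$.

\begin{lm}\label{lmRadon}
Let $\F$ have good reduction on $\PP^n_S$. Let $C\subset T^*\PP^n/S$ be a closed conical subset containing the singular support of the generic fiber. Then the Radon transform $\G$ of $\F$ is locally constant on the complement $U$ of $q^\vee(\PP(C))$.
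\end{lm}

\begin{proof}
The sheaf $\G$ is acyclic, since $q$ is smooth and $q^\vee$ is proper. It is locally constant on the generic fiber of $U$ by (a). It is locally constant near the generic point of the closed fiber, since $\F_{n-1}$ is acyclic. By purity of the branch locus, the cohomology sheaves of its generic fiber extend to local systems $\cL^i$ on $U$.

Let $x$ be a geometric point of the closed fiber of $U$. By acyclicity, $\G_x=\Gamma(U_{(x)}\times_S\bar\eta,\G)$. Since $U$ is smooth over $S$, this complex has cohomology groups $\cL^i_x$. Hence all specialization maps of $\G$ on $U$ are isomorphisms.
\end{proof}

The next statement is not used later. It shows that, at a prime of good reduction, the relative singular support $\overline{SS}_S\F$ of \cite[Definition 2.4.1]{S} is bounded by the singular support in characteristic $0$.

\begin{pr}\label{prsat}
Assume that the residue field of $S$ is algebraically closed. Let $\F$ have good reduction on $\PP^n_S$. Let $C$ be the union of the $0$-section and the closure of the singular support of the generic fiber. Then $\overline{SS}_S\F\subset C_{\bar s}$.
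\end{pr}

\begin{proof}
Let $v$ be the cubic Veronese embedding. By Lemma \ref{lmRadon}, the Radon transform of $v_*\F$ is locally constant outside $\Delta(C)$. By \cite[Lemmas 2.3.4.2, 2.4.3 and Proposition 2.4.10]{S}, the projectivization of $C'=\overline{SS}_Sv_*\F$ lies over $\Delta(C_{\bar s})$.

Let $(x,\xi)$ with $\xi\neq0$ be a closed point of the image of $C'$ in $T^*\PP^n_{\bar s}$. In suitable coordinates on an affine chart, $v$ is the inclusion $\A^n\times0\subset\A^n\times\A^e$. The automorphisms $(x,y)\mapsto(x+Ay,y)$ preserve $v_*\F$, and they permute the lifts of $\xi$ transitively. So $C'$ contains every lift of $\xi$. Hence every cubic with $F(x)=0$ and $dF(x)=\xi$ belongs to $\Delta(C_{\bar s})$. By Lemma \ref{lmcubic}.1, we have $(x,\xi)\in C_{\bar s}$. We conclude by \cite[Proposition 2.4.4]{S}.
\end{proof}

\section{Extension across a hyperplane}\label{sext}

Let $j\colon\A^n\to\PP^n$ be the open immersion and let $H$ be the hyperplane at infinity.

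\subsection{Polar degrees}

In this subsection, we work over an algebraically closed field $k$.

\begin{lm}\label{lmpencil}
Let $\cP$ be a perverse sheaf on $\A^n_k$ and let $t$ be a non-zero linear form. For $c\in\A^1$, let $H_c\subset\PP^n$ be the closure of $t^{-1}(c)$. Assume that
$$\Sigma=\{(x,c)\mid (x,H_c)\in\PP(SSj_!\cP)\}$$
is finite, and put $\K=t_!\cP$.

{\rm 1.} For $i\neq0$, the sheaf $\pH^i\K$ is constant.

{\rm 2.} We have
\begin{equation}\label{eqpencil}
\chi_c(\A^n,\cP)-{\rm rank}\,\K\geqq\sum_{x\in\A^n}(CC\cP,dt)_x.
\end{equation}
Equality holds if $k$ has characteristic $0$ and no point of $\Sigma$ lies over $H$.
\end{lm}

\begin{proof}
Let $Y=\{(x,c)\mid x\in H_c\}$. The projection $\bar t\colon Y\to\A^1$ is proper, and $Y$ contains $\A^n$ as the complement of a Cartier divisor. The pull-back $\cP_Y$ of $j_!\cP$ is the extension by zero of $\cP$. So it is perverse, and $\K=\bar t_*\cP_Y$. By (a), the vanishing cycles of $\cP_Y$ are supported on the finite set $\Sigma$. By perversity, they are concentrated in degree $-1$.

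1. It follows that $\pH^i\K$ has no vanishing cycles for $i\neq0$, and hence is locally constant. Let $c$ be the geometric generic point. By the affine Lefschetz theorem on the complement of $H_c$, the restriction $H^i(\PP^n,j_!\cP)\to H^i(H_c,j_!\cP)$ is bijective for $i<-1$. The hyperplane $H_c$ is $SSj_!\cP$-transversal. By \cite[Proposition 8.13]{CC} and the same theorem, the Gysin map $H^i(H_c,j_!\cP)(-1)\to H^{i+2}(\PP^n,j_!\cP)$ is bijective for $i>-1$. So the monodromy of ${\cal H}^i\K$ is trivial for $i\neq-1$, which proves 1.

2. By 1 and the Grothendieck--Ogg--Shafarevich formula, the left hand side of (\ref{eqpencil}) equals
$$\sum_{z\in\Sigma}\dim{\rm tot}\,\phi^{-1}_z(\cP_Y,\bar t)+{\rm Sw}_\infty{\cal H}^{-1}\K .$$
Every term is non-negative. By the Milnor formula, the points of $\A^n$ contribute the right hand side of (\ref{eqpencil}). Under the last assumption, there are no other terms.
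\end{proof}

Let $o\in\PP^{n\vee}$ be the point corresponding to $H$. The hyperplanes $H_c$ form a line through $o$, with $o$ removed. Such lines are parametrized by $\PP^{n-1}$. For a closed conical subset $C\subset T^*\PP^n$, projection from $o$ gives a map
\begin{equation}\label{eqrho}
\rho\colon\{(x,H')\in\PP(C)\mid H'\neq H\}\to\PP^{n-1}.
\end{equation}
For $C=SSj_!\cP$, its fiber at $t$ is $\Sigma$.

\begin{lm}\label{lmrho}
If $\dim C\leqq n$, the generic fiber of $\rho$ is finite. If $C$ is a union of conormal varieties, the restriction of $\rho$ to the locus $x\in H$ is not dominant.
\end{lm}

\begin{proof}
The first assertion holds because $\dim\PP(C)\leqq n-1$. For the second, let $C$ be the conormal variety of an irreducible $W$. If $W\not\subset H$, the locus $x\in H$ has dimension at most $n-2$. If $W\subset H$, then $C$ is stable under adding conormal vectors of $H$, so every non-empty fiber of $\rho$ has positive dimension.
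\end{proof}

For $0\leqq m\leqq n$, let $B_m$ be the scheme of pairs $(L,\tau)$, where $L\subset\A^n$ is an affine subspace of dimension $m$ and $\tau$ is a linear form on its direction. Set
$$I_m=\{(x,\xi,L,\tau)\in T^*\A^n\times B_m\mid x\in L,\ \xi|_L=\tau\}.$$
These schemes are defined and smooth over $\Z$. The projection $I_m\to T^*\A^n$ is a Grassmannian bundle of relative dimension $m(n-m)$, and $B_m$ has relative dimension $m(n-m)+n$.

\begin{df}
Let $Z$ be a conical $n$-cycle on $T^*\A^n_k$. We define its polar degree $\pi_m(Z)$ to be the degree over $B_m$ of the pull-back of $Z$ to $I_m$.
\end{df}

For the conormal bundle of a smooth subvariety $U$, this is the number of critical points of a generic linear function on a generic linear section of $U$, counted with multiplicity.

\begin{pr}\label{prpolar}
Let $\cP$ be a perverse sheaf on $\A^n_k$. Let $\chi_m=\chi_c(L,\cP[m-n])$ for the generic affine subspace $L$ of dimension $m$, and put $\chi_{-1}=0$. Then
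$$\chi_m+\chi_{m-1}\geqq\pi_m(CC\cP),$$
and equality holds if $k$ has characteristic $0$.
\end{pr}

\begin{proof}
For $m=0$, both sides equal the multiplicity of the $0$-section in $CC\cP$. Let $m\geqq1$. After extending $k$, the sheaf $\cP[m-n]|_L$ is perverse and $L$ is properly $SS\cP$-transversal. By (c), its characteristic cycle has top polar degree $\pi_m(CC\cP)$. So we may assume $m=n$.

By Lemma \ref{lmrho}, Lemma \ref{lmpencil} applies to the generic linear form $t$. The two sides of (\ref{eqpencil}) are $\chi_n+\chi_{n-1}$ and $\pi_n(CC\cP)$. In characteristic $0$, no point of $\Sigma$ lies over $H$, by (d) and Lemma \ref{lmrho}.
\end{proof}

\subsection{The criterion}

\begin{thm}\label{thmext}
Let $\cP$ be an acyclic perverse sheaf on $\A^n_S$ such that $CC\cP_{\bar s}=\spe CC\cP_{\bar\eta}$. Assume that
$$\pi_m(\spe CC\cP_{\bar\eta})=\pi_m(CC\cP_{\bar\eta})$$
for every $0\leqq m\leqq n$. Then $j_!\cP$ has good reduction.
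\end{thm}

\begin{proof}
The sheaf $\F=j_!\cP$ is perverse, and so are both fibers of $\cP$. We show that $\F_m$ is acyclic by induction on $m$. Applying Proposition \ref{prpolar} to the two fibers, we obtain
$$\chi_m(\F_{\bar s})+\chi_{m-1}(\F_{\bar s})\geqq\pi_m(CC\cP_{\bar s})=\pi_m(CC\cP_{\bar\eta})=\chi_m(\F_{\bar\eta})+\chi_{m-1}(\F_{\bar\eta}).$$
The terms $\chi_{m-1}$ agree by the induction hypothesis. Hence $\chi_m(\F_{\bar s})\geqq\chi_m(\F_{\bar\eta})$. By Lemma \ref{lmdrop}, equality holds and $\F_m$ is acyclic.
\end{proof}

The theorem is false over $k[[u]]$ in characteristic $p$. The Artin--Schreier sheaf defined by $z^p-z=ux$ is locally constant on $\A^1$, but its extension by zero is not acyclic.

\begin{cor}
Let $U\subset\A^n_S$ be a closed subscheme smooth over $S$ of pure relative dimension. Assume that the conormal bundles of its two fibers have the same polar degrees. Then, for every local system $\cL$ on $U$, the specialization maps $H^i_c(U_{\bar s},\cL)\to H^i_c(U_{\bar\eta},\cL)$ are isomorphisms.
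\end{cor}

\begin{proof}
Apply Theorem \ref{thmext} to a shift of the direct image of $\cL$. On each fiber, its characteristic cycle is ${\rm rank}\,\cL$ times the conormal bundle.
\end{proof}

\section{Heights}\label{sht}

\subsection{The arithmetic B\'ezout inequality}

Let $\bar L$ be $\cO(1)$ on $\PP^a_\Z$ with $e^{-1}$ times the Fubini--Study metric. On a product of projective spaces, we take the tensor product of these bundles. For a closed subset $V$ with irreducible components $V_i$, we put
$$d(V)=\sum_i\deg V_{i,\Q},\qquad h(V)=\sum_i\widehat{\deg}\bigl(\hat c_1(\bar L)^{\dim V_i}\,|\,V_i\bigr).$$
A component contained in the fiber at $p$ is called vertical. It contributes at least $\log p$ to $h(V)$. Any other component contributes at least its degree, since the Faltings height is non-negative \cite[3.2.4]{BGS}. Both $d$ and $h$ are subadditive for unions and decrease when components are discarded.

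Every quasi-projective $\Z$-scheme below is given with an immersion into a projective space. For a closed subset of such a scheme or of its generic fiber, we define $d$ and $h$ by taking the closure. For a polynomial, $\|\cdot\|$ denotes the sum of the absolute values of the coefficients. The letter $c$ denotes constants depending only on the ambient schemes and the morphisms between them. The following lemma collects standard consequences of \cite[Section 3]{BGS}.

\begin{lm}\label{lmBez}
{\rm 1.} Fix a morphism of quasi-projective $\Z$-schemes. If $V'$ is the inverse image, or the closure of the image, of a closed subset $V$, then $d(V')\leqq c\,d(V)$ and $h(V')\leqq c\,h(V)$.

{\rm 2.} If $V$ and $V'$ have no vertical components, then $d(V\times V')\leqq c\,d(V)d(V')$ and $h(V\times V')\leqq c\,(h(V)d(V')+d(V)h(V'))$.

{\rm 3.} If $V\subsetneq\PP^a_\Z$, there is a non-zero form $G$ over $\Z$ vanishing on $V$ with $\deg G\leqq c\,d(V)$ and $\log\|G\|\leqq c\,h(V)$.
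\end{lm}

\begin{proof}
We treat the heights; the arguments for the degrees are the same. We may assume the subsets irreducible. The binomial formula gives 2. It also gives $h(V\times\PP^b)\leqq c\,h(V)$ for vertical $V$.

1. If a fixed form $F$ of degree $r$ does not vanish on $V$, then \cite[3.2.1]{BGS} gives
$$h(V\cap{\rm div}F)\leqq r\,h(V)+c\,d(V)\leqq c\,h(V).$$
Iterating, we bound the intersection with any fixed closed subset.

Next, let $V'$ be the image of $V\subset\PP^a\times\PP^b$ in $\PP^b$. If the generic fiber of $V\to V'$ has positive dimension, we intersect $V$ with a coordinate hyperplane of $\PP^a$ not containing it, and keep a component dominating $V'$. So we may assume $V\to V'$ generically finite. Then $h(V')\leqq h(V)$, by the projection formula and the non-negativity of mixed intersection numbers \cite[3.2.4]{BGS}.

For a general morphism, we intersect the product of $\overline V$ and a projective space with the closure of the graph. We then keep the components meeting the graph and project.

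3. For $V$ vertical at $p$, take $G=p$. Otherwise, a coordinate projection of an affine chart maps $V$ onto a dense subset of a hypersurface. Let $G$ be its primitive equation, homogenized. The bounds follow from 1 and the comparison of the height of a hypersurface with the size of its equation \cite[3.3.1]{BGS}.
\end{proof}

\subsection{The six operations}

We call a closed subset of a cotangent bundle over $\Q$ {\em Lagrangian} if it is a union of conormal varieties. Good reduction at a prime $p$ refers to the strict henselization of $\Z_{(p)}$.

\begin{pr}\label{prext}
Let $C\subset T^*\A^n_\Q$ be Lagrangian. There exist a Lagrangian $C'\subset T^*\PP^n_\Q$ and an integer $M\geqq1$, with
$$d(C')\leqq c\,d(C),\qquad h(C')+\log M\leqq c\,h(C),$$
having the following properties.

{\rm (1)} If $\F$ is a sheaf on $\A^n_\Q$ with $SS\F\subset C$, then $SSj_!\F\subset C'$.

{\rm (2)} For every $p\nmid M$, the specialization at $p$ preserves the polar degrees of every component of $C$.
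\end{pr}

\begin{proof}
(1) Since $j_!$ is $t$-exact, we may assume $\F$ perverse. On a standard chart $U\subset\PP^n$, let $u$ be an equation of $H$. Ginsburg's formula \cite[Theorem 3.2]{Gin} states that
$$CCj_!\F=\lim_{s\to0}(CC\F+s\cdot d\log u).$$
By (d) and additivity, it applies to our coefficients. Take the closure in $T^*U\times\A^1$ of the image of $C|_{U-H}\times\A^1$ under $(x,\xi,s)\mapsto(x,\xi+s\,d\log u,s)$. Let $C'$ be the union, over the charts, of its fibers at $s=0$. It is Lagrangian by the formula, and it satisfies the bounds by Lemma \ref{lmBez}.

(2) We may assume $C$ irreducible and treat each $m$ separately. Let $\overline C$ be the closure of $C$ in $T^*\A^n_\Z$ and let $J\subset I_m$ be its inverse image. The scheme $J$ is integral and flat over $\Z$, and has the same dimension as $B_m$. Let $\overline J$ be its closure in $\PP^{2n}\times B_m$, and put $\partial=\overline J-J$. Let $M$ be the product of the primes at which $\partial$ has a vertical component. By Lemma \ref{lmBez}, we have
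$$\log M\leqq h(\partial)\leqq c\,h(C).$$

Let $p\nmid M$ and let $\zeta$ be the generic point of $B_{m,{\mathbf F}_p}$. The fiber of $\partial$ at $p$ lies in the closure of its generic fiber. So its dimension is less than that of $B_{m,{\mathbf F}_p}$, and $\partial$ has no point over $\zeta$. Hence $J$ is proper over the discrete valuation ring $\cO_{B_m,\zeta}$. It is flat over this ring and has finite generic fiber, so it is finite and flat. The degrees of its two fibers are $\pi_m(C)$ and $\pi_m(\spe C)$.
\end{proof}

\begin{df}
Let $u\colon X\to\PP^n_\Z$ be an immersion. Consider pairs $(C,N)$, where $C\subset T^*\PP^n_\Q$ is Lagrangian and contains the $0$-section, and $N\geqq1$ is an integer. Put $h(C,N)=h(C)+\log N$.

{\rm 1.} We say that a sheaf $\F$ on $X$ is controlled by $(C,N)$ if $SS(u_!\F)_\Q\subset C$ and if $u_!\F$ has good reduction at every $p\nmid N\ell$.

{\rm 2.} Let $T$ be a functor from sheaves on $X$ to sheaves on $Y$, defined for every $\Lambda$. We say that $T$ is bounded if there is a constant $c$ with the following property. For every $(C,N)$, there is $(C',N')$ with
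$$d(C')\leqq c\,d(C),\qquad h(C',N')\leqq c\,h(C,N)$$
such that, for every $\Lambda$, the functor $T$ sends sheaves controlled by $(C,N)$ to sheaves controlled by $(C',N')$.
\end{df}

Every sheaf is controlled by some pair, by \cite[2.13]{TF} applied to the families $G\times\PP^m\to G$. The numbers $d(\F)$ and $h(\F)$ of the introduction are those of the smallest such pair. Compositions of bounded functors are bounded, and so are cones of morphisms between them. Since $h(C)\geqq1$, we may always multiply $N$ by a fixed integer.

\begin{thm}\label{thmsix}
Let $f\colon X\to Y$ be a morphism of quasi-projective $\Z$-schemes.

{\rm 1.} The functors $f^*$, $f^!$, $f_!$, $f_*$ and $D$ are bounded.

{\rm 2.} There is a constant $c$ with the following property. For pairs $(C_1,N_1)$ and $(C_2,N_2)$, there is $(C,N)$ with
$$d(C)\leqq c\,d(C_1)d(C_2),\qquad h(C,N)\leqq c\,\bigl(h(C_1,N_1)d(C_2)+d(C_1)h(C_2,N_2)\bigr)$$
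such that $\F_1\otimes\F_2$ and ${\cal H}om(\F_1,\F_2)$ are controlled by $(C,N)$ whenever each $\F_i$ is a sheaf on $X$ controlled by $(C_i,N_i)$.

{\rm 3.} The pairs produced in {\rm 1} and {\rm 2} can be chosen so that the operations commute with reduction modulo every prime $p\neq\ell$ not dividing their integer.
\end{thm}

\begin{proof}
We first treat five operations on products of projective spaces, taken with their Segre embeddings.

(i) {\em Change of embedding.} Let $i$ be a Segre--Veronese embedding. Good reduction of $\F$ and of $i_*\F$ are equivalent, and $SSi_*\F=i_\circ SS\F$. By Lemma \ref{lmBez}.1, we may pass from $\F$ to $i_*\F$ and back at the cost of a constant. For the same reason, we may measure singular supports in the cotangent bundle of the product itself.

(ii) {\em The functor $\F\mapsto\F\otimes\Lambda_Z$ for a fixed locally closed $Z$.} Here $\Lambda_Z$ is extended by zero. First let $Z=\A^n\subset\PP^n$. Apply Proposition \ref{prext} to $C|_{\A^n}$, and let $p\nmid MN\ell$. By Theorem \ref{thmgood}, each $j^*\pH^i\F$ satisfies the assumptions of Theorem \ref{thmext} at $p$. Hence $j_!j^*\F$ has good reduction at $p$, and the functor is bounded.

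By (i) and a linear change of coordinates, this settles the case where $Z$ is the complement of a hypersurface of multidegree $(r,\ldots,r)$. The primes dividing all coefficients of its equation are put into $N$. Taking a cone, we obtain the case of the hypersurface itself. Composition gives the case of a closed subset, and another cone gives the general case.

(iii) {\em Direct image by $f\colon\PP^a\times\PP^b\to\PP^b$.} Let $\overline C$ be the closure of $C$ over $\Z$, and let $W$ be its intersection with $\PP^a\times T^*\PP^b$. Then $f_\circ\overline C$ is the image of $W$. Its generic fiber is isotropic \cite[Proposition 8.3.11]{KS}, and so has dimension at most $b$. Let $C'$ be the union of the components of dimension $b$ of this generic fiber. It is Lagrangian, and it contains $SS(f_*\F)_\Q$ by (a).

Let $M$ be the product of the primes at which $W$ has a vertical component. For $p\nmid M$, the fiber of $f_\circ\overline C$ at $p$ lies in the closure of the generic fiber, and hence has dimension at most $b$. By Proposition \ref{prfun}.2, the sheaf $f_*\F$ is controlled by $(C',MN)$. Lemma \ref{lmBez}.1 gives the bounds.

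(iv) {\em External product.} By (b) and Proposition \ref{prfun}.1, the sheaf $\F_1\boxtimes\F_2$ is controlled by $(C_1\times C_2,N_1N_2)$. Lemma \ref{lmBez}.2 gives bounds of the form in 2.

(v) {\em Duality.} By (b) and Proposition \ref{prfun}.1, the same pair controls $\F$ and $D\F$.

Now let $u\colon X\to\PP^a$ and $v\colon Y\to\PP^b$ be the immersions. Let $\Gamma\subset\PP^a\times\PP^b$ be the graph of $f$, and let $\Gamma_0\subset\PP^a\times\PP^a$ be the graph of the identity of $X$. We have
\begin{align*}
u_!f^*\G&={\rm pr}_{1*}((\Lambda\boxtimes v_!\G)\otimes\Lambda_\Gamma),\\
v_!f_!\F&={\rm pr}_{2*}((u_!\F\boxtimes\Lambda)\otimes\Lambda_\Gamma),\\
u_!(\F_1\otimes\F_2)&={\rm pr}_{1*}((u_!\F_1\boxtimes u_!\F_2)\otimes\Lambda_{\Gamma_0}),\\
u_!D\F&=D(u_!\F)\otimes\Lambda_X .
\end{align*}
This proves 1 and 2 for $f^*$, $f_!$, $\otimes$ and $D$. By biduality \cite[4.3]{TF}, we have $f_*=Df_!D$, $f^!=Df^*D$ and ${\cal H}om(\F_1,\F_2)=D(\F_1\otimes D\F_2)$. This proves 1 and 2 for the remaining operations.

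The operations $f^*$, $f_!$ and $\otimes$ always commute with reduction. So does $D$ on acyclic sheaves, by Proposition \ref{prfun}.1. At each step above, the new integer is a multiple of the old ones. Hence 3 follows.
\end{proof}

\subsection{Varieties and exponential sums}

\begin{cor}\label{corvar}
For $n,r\geqq1$, there is a constant $c$ with the following property. Let $V\subset\A^n_\Z$ be defined by polynomials $f_1,\ldots,f_r$ with $\deg f_i\leqq d$ and $\|f_i\|\leqq e^h$, where $d\geqq1$ and $h\geqq0$. Then there is a pair $(C,N)$ with
$$d(C)\leqq c\,d^n,\qquad h(C)+\log N\leqq c\,d^n(h+\log2d)$$
that controls $\Lambda_V$ for every $\Lambda$. For all primes $p\nmid N$ and $\ell\neq p$, we have
$$H^i_c(V_{\Fp},\Lambda)\cong H^i_c(V_{\overline\Q},\Lambda),\qquad H^i(V_{\Fp},\Lambda)\cong H^i(V_{\overline\Q},\Lambda),$$
and the groups on the right are unramified at $p$.
\end{cor}

\begin{proof}
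The graph $\Gamma\subset\A^{n+r}_\Z$ of $(f_1,\ldots,f_r)$ is smooth over $\Z$. Its conormal bundle $C_0$ is the image of the immersion
$$\varphi(x,\lambda)=\Bigl(x,\ f(x),\ -\sum_i\lambda_i\nabla f_i(x),\ \lambda\Bigr).$$
Together with $1$, the coordinates of $\varphi$ define sections of $M=\cO(d,1)$ on $\PP^n\times\PP^r$, each with $\|\cdot\|\leqq rde^h$.

Put $A=h+\log d+c$, and give $M$ its canonical metric multiplied by $e^{-A}$. On the closure of the graph of $\varphi$, the sections define a morphism $\varphi^*\bar L\to\bar M$ of norm at most $1$. Both metrized line bundles are nef, and the canonical metric has self-intersection $0$ \cite{Zh}. Hence
$$d(C_0)\leqq\binom{n+r}{r}d^n,\qquad h(C_0)\leqq(n+r+1)\,A\binom{n+r}{r}d^n .$$
By Proposition \ref{prext} and Theorem \ref{thmext}, the sheaf $\Lambda_\Gamma$ is controlled by a pair of the stated size. The sheaf $\Lambda_V$ is its pull-back by the fixed immersion $\A^n\times0\to\A^{n+r}$. So Theorem \ref{thmsix} gives $(C,N)$.

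For $p\nmid N\ell$, the sheaf $j_!\Lambda_V$ is acyclic at $p$, and this gives the assertion on $H^i_c$. For $H^i$, we enlarge $N$ and apply Theorem \ref{thmsix} to the direct image by $\A^n_\Z\to{\rm Spec}\,\Z$.
\end{proof}

\medskip\noindent{\it Example.}
The term $d^nh$ cannot be improved. Let $b=[d/n]\geqq1$, and put $f_i=x_i(x_i-1)\cdots(x_i-b+1)$ for $i\leqq n$. Let $h$ be large with respect to $d$. For the points $a\in\{0,\ldots,b-1\}^n$, choose distinct primes $q_a$ between $e^{h/3}$ and $e^{h/2}$. Lagrange interpolation gives $f_{n+1}\in\Z[x]$ of degree at most $d$, with $\|f_{n+1}\|\leqq e^h$ and $f_{n+1}(a)=(b-1)!^n\,q_a$. Then $V_\Q$ is empty, while $V$ has a point modulo every $q_a$. Hence $\log N\geqq b^nh/3$.

\medskip
Katz and Laumon \cite{KL} proved that the exponential sums attached to a perverse sheaf over $\Z$ have cohomology in a single degree outside a hypersurface independent of $p$; see also \cite{FK}. We bound the degree and the height of this hypersurface. For a non-trivial character $\psi\colon{\mathbf F}_p\to\Lambda^\times$, let $\cL_\psi$ denote the Artin--Schreier sheaf.

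\begin{thm}\label{thmexp}
For $n\geqq1$, there is a constant $c$ with the following property. For every pair $(C,N)$, there is a non-zero form $G\in\Z[y_1,\ldots,y_n]$ with
$$\deg G\leqq c\,d(C),\qquad\log\|G\|\leqq c\,h(C,N)$$
such that the following holds. Let $\F$ be a sheaf on $\A^n_\Z$ controlled by $(C,N)$, with $\F_\Q$ perverse. Then, for every $p\neq\ell$, every $\psi$ and every $y\in\Fp^{\,n}$ with $G(y)\neq0$, we have
$$H^i_c(\A^n_{\Fp},\F\otimes\cL_\psi(x\cdot y))=0\qquad\text{for }i\neq0 .$$
\end{thm}

\begin{proof}
Let $(y_0:y)$ be the coordinates of $\PP^{n\vee}$, so that $o=(1:0)$. Let $\overline C$ be the closure of $C$ over $\Z$.

By Lemmas \ref{lmrho} and \ref{lmBez}, there is a non-zero form $G_1(y)$ of the required size vanishing on the image of the locus $x\in H$ under the map (\ref{eqrho}) for $\overline C$. Likewise, there is a non-zero form $P(y_0,y)$ of the required size vanishing on $q^\vee(\PP(\overline C))$. Let $G_2(y)$ be the leading coefficient of $P$ as a polynomial in $y_0$. We put $G=Ny_1G_1G_2$.

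Assume $G(y)\neq0$. Then $j_!\F$ has good reduction at $p$, and $\cP=\F_{\Fp}$ is perverse. Put $t=x\cdot y$ and $\K=t_!\cP$. Since $G_2(y)\neq0$, the set $\Sigma$ of Lemma \ref{lmpencil} lies over finitely many points of $\A^1$. Since $G_1(y)\neq0$, its fibers are closed subsets of $\PP^n$ disjoint from $H$. Hence $\Sigma$ is finite, and $\pH^i\K$ is constant for $i\neq0$.

We show that $\K$ is tamely ramified at $\infty$. Lift $y$ to a vector $\tilde y$ over the Witt ring $W$ of $\Fp$. Up to the sign of the coordinate, $\K$ is the closed fiber of the restriction of the Radon transform of $j_!\F$ to the line $\{(y_0:\tilde y)\}=\A^1_W$. By Lemma \ref{lmRadon}, this restriction is locally constant outside $P(y_0,\tilde y)=0$. That locus is finite over $W$, because the leading coefficient is a unit. So the restriction is locally constant on a punctured neighborhood of the section $\infty$ of $\PP^1_W$. Since $W$ has characteristic $0$, Abhyankar's lemma \cite[XIII 5.5]{SGA1} gives the tameness.

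The cohomology in question is that of $\K\otimes\cL_\psi$ on $\A^1$, with compact support. The constant sheaves $\pH^i\K$ for $i\neq0$ contribute nothing. The perverse sheaf $\pH^0\K\otimes\cL_\psi$ is totally wildly ramified at $\infty$. So its cohomology with and without compact support agree. By the affine Lefschetz theorem, it is concentrated in degree $0$.
\end{proof}

\begin{cor}
In Corollary {\rm\ref{corvar}}, assume that $V_\Q$ has dimension $n-r$. Then there is a non-zero form $G$ over $\Z$ with
$$\deg G\leqq c\,d^n,\qquad\log\|G\|\leqq c\,d^n(h+\log2d)$$
such that $H^i_c(V_{\Fp},\cL_\psi(x\cdot y))=0$ for $i\neq n-r$, for all $p$, $\Lambda$ and $\psi$, and for every $y\in\Fp^{\,n}$ with $G(y)\neq0$.
\end{cor}

\begin{proof}
Since $V_\Q$ is a complete intersection, the sheaf $\Lambda_V[n-r]$ is perverse over $\Q$. The assertion follows from Corollary \ref{corvar} and Theorem \ref{thmexp}.
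\end{proof}

\end{document}
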